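# The optimal almost everywhere bound for the discrepancy of $(n_kx)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate in Weyl's theorem that $(n_kx)$ is equidistributed modulo one for almost every $x$, where $(n_k)$ is an arbitrary increasing sequence of positive integers. For nondecreasing $\psi$, the bound $ND_N(n_kx)=O(\sqrt N\,\psi(N))$ holds almost everywhere for every such sequence if and only if $\sum_N(\log\log N)^2/(N\psi(N)^2)<\infty$. In particular, the optimal exponent of $\log N$ is $1/2$. This closes the gap between the upper bound $3/2$ of R. C. Baker (1981) and the lower bound $1/2$ of Berkes and Philipp (1994).

## 1. Introduction

Let $n_1<n_2<\cdots$ be positive integers, and put
$$\Delta_N(x)=ND_N(n_kx)=\sup_{0\le a<b\le1}\Big|\#\{k\le N:\{n_kx\}\in[a,b)\}-N(b-a)\Big|.$$
By Koksma's inequality, $\Delta_N(x)$ controls the sums $\sum_{k\le N}f(n_kx)$ simultaneously for all $1$-periodic $f$ of mean zero and bounded variation.

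Aistleitner, Frühwirth and Prochno [3] determined, for lacunary sequences, the point at which arithmetic relations among the $n_k$ can make the tails of such sums heavier than Gaussian. We determine how large arithmetic effects can be with no gap condition or Diophantine condition, uniformly in $f$. In its almost everywhere form, this is the problem of the optimal rate in Weyl's theorem [14] that $\Delta_N(x)=o(N)$ for almost every $x$.

### Previous results

Erdős and Koksma [7] and Cassels [6] proved that $\Delta_N(x)\ll\sqrt N(\log N)^{5/2+\varepsilon}$ almost everywhere. The best known bound is due to Baker [4]:
$$\Delta_N(x)\ll\sqrt N(\log N)^{3/2+\varepsilon}\qquad\text{a.e.}$$
Berkes and Philipp [5] showed that the exponent cannot be less than $1/2$. More precisely, for the exponential sums $\sum_{k\le N}e^{2\pi in_kx}$ and sufficiently regular $\psi$, they showed that the bound $\sqrt N\psi(N)$ holds almost everywhere for all sequences exactly when $\sum 1/(N\psi(N)^2)<\infty$. The survey of Aistleitner, Berkes and Tichy [2, §2] calls the optimal exponent for the discrepancy "one of the most fundamental problems in metric discrepancy theory".

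For one *fixed* mean-zero $f$ of bounded variation, Lewko and Radziwiłł [11], improving on Aistleitner, Berkes and Seip [1], proved
$$\sum_{k\le N}f(n_kx)\ll\sqrt{N\log N}\,(\log\log N)^{3/2+\varepsilon}\qquad\text{a.e.}$$
They record the conjecture that the optimal exponent of $\log\log N$ is $1/2$. As [2] explains, these results do not control the supremum over intervals.

### New results

Write $\varphi(x)=\{x\}-\frac12$.

**Theorem 1.** *Let $\psi:\mathbb N\to(0,\infty)$ be nondecreasing, and consider the series*
$$\sum_{N\ge3}\frac{(\log\log N)^2}{N\psi(N)^2}.\tag{1}$$

*(a) If (1) converges, then for every increasing sequence of positive integers, $\Delta_N(x)=o(\sqrt N\psi(N))$ for almost every $x$.*

*(b) If (1) diverges, then there is an increasing sequence of positive integers such that, for almost every $x$,*
$$\limsup_{N\to\infty}\frac{\Delta_N(x)}{\sqrt N\psi(N)}=\limsup_{N\to\infty}\frac{|\sum_{k\le N}\varphi(n_kx)|}{\sqrt N\psi(N)}=\infty.$$

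For example, the bound
$$\Delta_N(x)\ll\sqrt{N\log N}\,(\log\log N)^{3/2}(\log\log\log N)^{1/2+\varepsilon}\qquad\text{a.e.}$$
holds for every sequence when $\varepsilon>0$, and fails for some sequence when $\varepsilon=0$. Part (b) also shows that the exponent $3/2$ of Lewko and Radziwiłł is optimal, so the conjecture above is false.

Part (a) follows from a distributional estimate for $\Delta_N^*=\max_{\nu\le N}\Delta_\nu$.

**Theorem 2.** *Let $K\ge1$ and $N\ge16$. For all positive integers $n_1<\dots<n_N$ and all measurable $E\subset[0,1]$,*
$$\int_E\Delta_N^*\,dx\ll_K\sqrt N\Big(|E|^{1/2}\log\log N+|E|^{3/4}(\log\log N)^2+(\log N)^{-K}\Big).\tag{2}$$
*Consequently, for $(\log\log N)^2\le t\le(\log N)^K$,*
$$\big|\{x:\Delta_N^*(x)>t\sqrt N\log\log N\}\big|\ll_K t^{-2}.\tag{3}$$

Proposition 8 below shows that (3) is sharp throughout its range. Taking $E=[0,1]$ gives $\int\Delta_N^*\ll\sqrt N(\log\log N)^2$, whereas the Erdős–Turán inequality gives $\sqrt N\log N$. We determine the worst-case mean only up to one factor of $\log\log N$.

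### Method

With $S(x)=\sum_{k\le N} e(n_kx)$ and $e(x)=e^{2\pi ix}$, we must bound
$$\sup_y\Big|\sum_{h\le N}h^{-1}e(hy)S(hx)\Big|.$$
The difficulty is that $y$ depends on $x$. Section 2 proves a decorrelation inequality for coprime dilates in which the test vector may depend arbitrarily on $x$. It assumes no moment of $S$ beyond the second. Section 3 combines it with shifts $x\mapsto x+t/\ell^j$, for primes $\ell$, to obtain cancellation in sums over $h=\ell m$, uniformly in $y$. Section 4 deduces the upper bounds, and Section 5 proves the lower bounds.

Several ingredients have known origins. Separating the primes at a power of $\log N$ follows [11]. Comparing the dilates by two primes is in the spirit of Kátai [10] and Matomäki, Radziwiłł and Tao [12]. The weights in Section 4 are Ramaré's. The lower bound combines Gál's sets [8] with the Erdős–Fortet mechanism used in [3], in which a conditional variance is large on a small set.

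We use Mertens' estimates and two other standard results.

* **Carleson–Hunt inequality** [9]: $\big\|\max_\nu|\sum_{1\le n\le\nu}a_ne(nx)|\big\|_2^2\ll\sum|a_n|^2$.
* **Large sieve** [13]: if the points $u_i$ are $1/M$-separated modulo one, then $\sum_i|\sum_{M<m\le2M}a_me(mu_i)|^2\ll M\sum|a_m|^2$.

We write $\mathbb T=\mathbb R/\mathbb Z$, and $\mathbb E$ denotes an average. Implied constants are absolute unless indicated otherwise.

## 2. A decorrelation inequality

**Proposition 3.** *Let $N\ge3$, and let $\mathcal H$ be a set of $J\ge(\log N)^{100}$ pairwise coprime integers greater than $1$. Let $(U_h)_{h\in\mathcal H}$ be commuting unitary operators on a finite-dimensional Hilbert space $V$. Let*
$$\mathbf g(x)=\sum_{n\in B}v_ne(nx),\qquad B\subset\mathbb Z,\quad \#B\le N,\quad v_n\in V,\quad\sum_n|v_n|^2\le1.$$
*Suppose that $\mathbb E_{h\in\mathcal H}\sum_n|\langle U_hv_n,w\rangle|^2\le\rho$ for every unit vector $w$. Then for every measurable $E\subset\mathbb T$,*
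$$\int_E\max_{|w|=1}\mathbb E_{h\in\mathcal H}|\langle U_h\mathbf g(hx),w\rangle|\,dx\le\rho^{1/4}|E|^{3/4}+O(J^{-1/200}).$$

*Proof.* The left side is at most $1$, so we may assume that $J$ is large. By choosing a measurable near-maximizer, it suffices to bound
$$I=\mathbb E_h\int|\langle U_h\mathbf g(hx),w(x)\rangle|\,dx$$
for a measurable function $w:\mathbb T\to V$ with $|w|=1_E$.

To make dilations invertible, we pass to the compact group $\Sigma$ dual to the discrete group $\mathbb Q$, with Haar probability measure. Its characters are $e_\xi$, $\xi\in\mathbb Q$. Each nonzero rational $r$ acts as a measure-preserving automorphism, with $e_\xi(rx)=e_{r\xi}(x)$. The natural projection $\Sigma\to\mathbb T$ preserves measure and commutes with multiplication by integers. We pull back $\mathbf g$, $w$ and $E$, so that $e(nx)$ becomes $e_n(x)$.

**Step 1: an averaged projection.** Give operators on $V$ the Hilbert–Schmidt norm, also written $|\cdot|$. For operator-valued functions $Y$ on $\Sigma$, define
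$$(T_hY)(x)=U_h^*\,Y(x/h)\,U_h,\qquad T=\mathbb E_hT_h.$$
The $T_h$ are commuting unitaries on $L^2$, so $T$ is normal. Both $T$ and $T^*$ are contractions on $L^2$ and on $L^\infty$.

Put $W=T(ww^*)$. Then
$$\langle W(x)v,v\rangle=\mathbb E_h|\langle U_hv,w(x/h)\rangle|^2,\qquad \operatorname{tr}W(x)=\mathbb E_h1_E(x/h)\le1.$$
In particular $0\le W\le1$ and $\int\operatorname{tr}W=|E|$. The hypothesis gives
$$\sum_n\|Wv_n\|_2^2\le\sum_n\int\langle Wv_n,v_n\rangle\le\rho|E|.\tag{4}$$
Substituting $x\mapsto x/h$ in $I$ and applying Cauchy–Schwarz in $h$, we get
$$I\le\int(\operatorname{tr}W)^{1/2}\langle W\mathbf g,\mathbf g\rangle^{1/2}\le\int(\operatorname{tr}W)^{1/2}\,|\mathbf g|^{1/2}\,|W\mathbf g|^{1/2}.\tag{5}$$

**Step 2: approximating $W$ by an element of the range of $T^k$.** Set
$$k=\lceil J^{1/100}\rceil\ge\log N,\qquad m=2\lceil J^{1/20}\rceil,\qquad\lambda=k/\sqrt m\ll J^{-1/100}.$$
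Define polynomials
$$R(s)=\sum_{0\le i<m}(1-s)^i,\qquad P(s)=s^kR(s)^k=\big(1-(1-s)^m\big)^k,$$
and put $Z=P(T^*T)W$. Since $W=T(ww^*)$ and $\|ww^*\|_2\le1$, the spectral theorem gives
$$\|W-Z\|_2\le\sup_{0\le s\le1}\sqrt s\,(1-P(s))\le\sup_{s\ge0}k\sqrt s\,e^{-ms}\le\lambda.\tag{6}$$
By normality, $Z=T^kZ'$ with $Z'=(T^*)^kR(T^*T)^kW$. The operator $R(T^*T)$ has norm at most $m$ on $L^2$ and at most $2^m$ on $L^\infty$. Hence $\|Z'\|_2\le m^k$ and $\|Z'\|_\infty\le2^{mk}$, so
$$\big\||Z'|^2\big\|_{m/(m-1)}\le\|Z'\|_2^{2-2/m}\|Z'\|_\infty^{2/m}\le(4m^2)^k.\tag{7}$$

**Step 3: the nonzero Fourier coefficients of $Z^*Z$ are exponentially small.** We claim that for $\xi\in\mathbb Q\setminus\{0\}$ and unit vectors $v,v'$,
$$\Big|\int\langle Zv,Zv'\rangle\,e_\xi\Big|\le2e^{-2k}.\tag{8}$$

Let $d,d',d_1,d_2,\dots$ be independent copies of the product $h_1\cdots h_k$ of $k$ independent uniform elements of $\mathcal H$. Write $U_d=U_{h_1}\cdots U_{h_k}$. Then $Z(x)=\mathbb E_d\,U_d^*Z'(x/d)U_d$.

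Expand both copies of $Z$, substitute $x\mapsto dd'x$, and apply $U_dU_{d'}$ to both sides of the inner product. With $X_d=U_dZ'(dx)$, the integral in (8) becomes
$$\int\mathbb E_{d,d'}\,\langle X_{d'}U_dv,\;X_dU_{d'}v'\rangle\,e_{\xi dd'}(x)\,dx.$$
In an orthonormal basis the inner product equals
$$\sum_{i,j,l}\Big[\overline{(X_d)_{il}}\,(U_dv)_j\Big]\Big[(X_{d'})_{ij}\,\overline{(U_{d'}v')_l}\Big].$$
For fixed $x$, the first bracket depends only on $d$, and its $\ell^2$ norm in $(i,j,l)$ is $|Z'(dx)|$. The second depends only on $d'$ and has norm $|Z'(d'x)|$.

Let $\kappa(x)$ be the norm of the operator with kernel $e_{\xi dd'}(x)$ on $L^2(\mathcal H^k)$, with uniform probability measure. The left side of (8) is then at most
$$\int\kappa(x)\,\mathbb E_d|Z'(dx)|^2\,dx=\int|Z'|^2\,\bar\kappa,\qquad\text{where }\ \bar\kappa(x)=\mathbb E_d\,\kappa(x/d).\tag{9}$$
Put $\eta=\xi(d_1-d_2)(d_3-d_4)$. The operator norm is at most the Schatten $4$-norm, so $\kappa^4\le\mathbb E_{d_1,\dots,d_4}e_\eta$. By Jensen's inequality,
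$$\bar\kappa^4\le\mathbb E_{d_1,\dots,d_4}\,\mathbb E_d\,e_{\eta/d}.\tag{10}$$

For fixed $\eta\ne0$, orthogonality gives
$$\|\mathbb E_d\,e_{\eta/d}\|_m^m=\mathbb P\Big(\sum_{i=1}^m\frac{(-1)^i}{d^{(i)}}=0\Big),$$
where the $d^{(i)}$ are independent copies of $d$. They involve $mk$ draws from $\mathcal H$. If some $h$ is drawn exactly once, then a prime factor of $h$ divides exactly one denominator, and the sum is nonzero. So the sum can vanish only if at least $mk/2$ draws repeat an earlier draw. This has probability at most
$$2^{mk}(mk/J)^{mk/2}=\theta^{mk/2},\qquad\text{where }\ \theta=4mk/J<1.$$
Also $\mathbb P(\eta=0)\le2(k/J)^k\le2\theta^{k/2}$, since $d_1=d_2$ forces each of the $k$ draws for $d_2$ to be among those for $d_1$.

Minkowski's inequality in (10) now gives $\|\bar\kappa^4\|_m\le3\theta^{k/2}$. Hence $\|\bar\kappa\|_m\le\|\bar\kappa\|_{4m}\le2\theta^{k/8}$. By Hölder's inequality and (7), the quantity (9) is at most $2(4m^2\theta^{1/8})^k$. Since
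$$4m^2\theta^{1/8}\ll J^{1/10-94/800}\longrightarrow0,$$
this proves (8).

**Step 4: conclusion.** Expand $\|Z\mathbf g\|_2^2$ and apply (8) to the terms with $n\ne n'$. As $(\sum|v_n|)^2\le N\le e^k$, we obtain
$$\|Z\mathbf g\|_2^2\le\sum_n\|Zv_n\|_2^2+2e^{-k}.$$
By (4) and (6), it follows that $\|Z\mathbf g\|_2\le(\rho|E|)^{1/2}+O(\lambda)$. Insert
$$|W\mathbf g|^{1/2}\le|Z\mathbf g|^{1/2}+|W-Z|^{1/2}|\mathbf g|^{1/2}$$
in (5). Hölder's inequality gives
$$I\le|E|^{1/2}\|\mathbf g\|_2^{1/2}\|Z\mathbf g\|_2^{1/2}+\|\mathbf g\|_2\|W-Z\|_2^{1/2}\le\rho^{1/4}|E|^{3/4}+O(\lambda^{1/2}).\qquad\square$$

For a set $B$ of at most $N$ integers, write
$$\mu(B)=\frac{\#B}N,\qquad g_B(x)=\frac1{\sqrt N}\sum_{n\in B}e(nx).$$
Thus $\|g_B\|_2^2=\mu(B)\le1$.

**Corollary 4.** *Let $\mathcal H$ be as in Proposition 3.*

*(i) If the sets $B_i$ are disjoint, $\sum_i\mu(B_i)\le1$ and $\mu(B_i)\le\rho$ for all $i$, then*
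$$\int_E\max_i\mathbb E_h|g_{B_i}(hx)|\,dx\le\rho^{1/4}|E|^{3/4}+O(J^{-1/200}).$$

*(ii) Let $Q$ be coprime to every $h\in\mathcal H$, and let $\mu(B)\le1$. Suppose that each congruence $hn\equiv a\pmod Q$ has at most $\rho JN$ solutions $(h,n)\in\mathcal H\times B$. Then*
$$\int_{\mathbb T}\ \sup_{|c_h|\le1}\ \mathbb E_{t\bmod Q}\big|\mathbb E_h\,c_h\,g_B(h(x+t/Q))\big|\,dx\le\rho^{1/4}+O(J^{-1/200}).$$

*Proof.* Write $\delta_i$ for standard basis vectors. For (i), take $U_h=1$ and $v_n=N^{-1/2}\delta_i$ for $n\in B_i$.

For (ii), take $V=\ell^2(\mathbb Z/Q\mathbb Z)$, $U_h\delta_a=\delta_{ha}$ and $v_n=N^{-1/2}\delta_n$. The hypothesis of Proposition 3 holds, and
$$g_B(h(x+t/Q))=\sum_{a\bmod Q}(U_h\mathbf g(hx))_a\,e(at/Q).$$
By Cauchy–Schwarz and Parseval, the average over $t$ is at most
$$|\mathbb E_hc_hU_h\mathbf g(hx)|\le\max_{|w|=1}\mathbb E_h|\langle U_h\mathbf g(hx),w\rangle|.\qquad\square$$

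## 3. A bilinear estimate

Let $z$ be a power of two with $(\log N)^{200}\le z\le N$. Call a positive integer *rough* if all its prime factors exceed $z$. Throughout this section, $M\ge z$ is a power of two, and all frequency sets have at most $N$ elements.

**Lemma 5.** *Let $\mathcal M\subset(M,2M]$ be a set of rough integers, and let the $B_i$ be as in Corollary 4(i). Then*
$$\int_E\max_i\frac1M\sum_{m\in\mathcal M}|g_{B_i}(mx)|\,dx\le\frac{\#\mathcal M}M\rho^{1/4}|E|^{3/4}+O(z^{-1/400}).$$

*Proof.* Split $(M,2M]$ into $M/z$ intervals of length $z$. The rough integers in any one interval are pairwise coprime. Apply Corollary 4(i) in each interval containing at least $\sqrt z$ elements of $\mathcal M$. The other intervals contain at most $M/\sqrt z$ elements in total. Their contribution is at most $z^{-1/2}$, because $\|\max_i|g_{B_i}|\|_2\le1$. $\square$

Fix coefficients $|\beta_m|\le1$ supported on the rough integers in $(M,2M]$, and put
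$$G_B(x,y)=\frac1M\sum_m\beta_m\,e(my)\,g_B(mx).$$
This is additive over disjoint unions of sets $B$, and
$$\big\|\sup_y|G_B(\cdot,y)|\big\|_2\le\mu(B)^{1/2},\qquad G_{B+a}(x,y)=G_B(x,y+ax).\tag{11}$$
The next lemma gives two situations in which two such sums are rarely large at the same $y$.

**Lemma 6.** *Let $\ell$ be a prime in $(z,M/z^2]$, let $q=\ell^j$ with $j\ge0$, and let $B\subset a+q\mathbb Z$.*

*(a) If $B'$ is disjoint from $a+q\mathbb Z$, then*
$$\int\sup_y\min\big(|G_B(x,y)|,\,|G_{B'}(x,y)|\big)\,dx\ll z^{-1/1200}.$$

*(b) Suppose that every residue class modulo $\ell q$ contains at most $\varepsilon N$ elements of $B$. If $\ell'\ne\ell$ is a prime in $(z,M/z^2]$, then*
$$\int\sup_y\min\big(|G_B(\ell x,\ell y)|,\,|G_B(\ell'x,\ell'y)|\big)\,dx\ll\varepsilon^{1/12}+z^{-1/1200}.$$

*Proof.* By (11) we may translate the sets and assume $a=0$. Define
$$(d,d',Q,C)=\begin{cases}(1,\,1,\,q,\,B')&\text{in case (a)},\\(\ell,\,\ell',\,\ell q,\,\ell'B)&\text{in case (b)}.\end{cases}$$
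In both cases the integrand is
$$\Phi(x)=\sup_y\min\big(|G_B(dx,dy)|,\,|G_C(x,d'y)|\big).$$
For $0\le i<M$, let $I_i=[i/M,(i+1)/M]\subset\mathbb T$, and put
$$a_i(x)=\sup_{u\in I_i}|G_B(dx,u)|,\qquad b_i(x)=\sup_{y:\,dy\in I_i}|G_C(x,d'y)|.$$
Then $\Phi^3\le\sum_ia_i^2b_i$. The large sieve, applied separately to even and odd $i$, gives
$$\int\sum_ia_i^2\ll\int\frac1M\sum_{M<m\le2M}|g_B(dmx)|^2\,dx\le1.$$
Since $dB\subset Q\mathbb Z$, each $a_i$ is invariant under $x\mapsto x+1/Q$. Put $b(x)=\max_i\mathbb E_{t\bmod Q}\,b_i(x+t/Q)$. Jensen's and Hölder's inequalities give
$$\int\Phi\le\int\big(\mathbb E_t\Phi(x+t/Q)^3\big)^{1/3}dx\le\int\Big(\sum_ia_i^2\Big)^{1/3}b^{1/3}\ll\Big(\int b\Big)^{1/3}.\tag{12}$$

To bound $b$, partition the integers of $(M,2M]$ into at most $M/z+d\le2M/z$ progressions with difference $d$ and at most $z$ terms. In each progression, let $\mathcal H$ be the set of rough terms not divisible by $\ell$. These terms are coprime to $Q$. They are also pairwise coprime, because their differences have the form $sd$ with $0<|s|<z$. Discard the multiples of $\ell$ and all sets $\mathcal H$ with fewer than $\sqrt z$ elements. This discards $O(M/\sqrt z)$ integers.

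Write the elements of a remaining set $\mathcal H$ as $h=h_0+sd$ with $0\le s<z$. If $dy\in I_i$, then
$$e(hd'y)=e(h_0d'y)\,e(sd'i/M)+O(1/z),$$
because $zd'/M\le1/z$. Therefore
$$b_i(x)\le\sum_{\mathcal H}\frac{\#\mathcal H}M\big|\mathbb E_{h\in\mathcal H}\,c_{h,i}\,g_C(hx)\big|+r(x).$$
Here $c_{h,i}=\beta_he(sd'i/M)$ is independent of $x$, while $r\ge0$ is independent of $i$ and satisfies $\int r\ll z^{-1/2}$.

We apply Corollary 4(ii) to each $\mathcal H$ and the set $C$.

In case (a), no $n\in C$ is divisible by $Q$, and distinct $h,h'\in\mathcal H$ satisfy $0<|h-h'|<\ell$. So for each fixed $n$ the residues $hn\bmod Q$ are distinct. We may take $\rho=z^{-1/2}$.

In case (b), each $h\ell'$ is invertible modulo $Q$, so we may take $\rho=\varepsilon$.

In either case $\int b\ll\rho^{1/4}+z^{-1/400}$, and (12) completes the proof. $\square$

**Proposition 7.** *Let $\gamma=10^{-7}$. Let $L\ge z$ be an integer with $2Lz^2\le M$, and let $\mathcal L$ be the set of primes in $(L,2L]$. For every set $B$ of at most $N$ integers,*
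$$\Theta(B):=\int\sup_y\frac1L\sum_{\ell\in\mathcal L}|G_B(\ell x,\ell y)|\,dx\ll z^{-2\gamma}.$$

*Proof.* The function $\Theta$ is subadditive over disjoint unions, and $\Theta(B)\le\int\sup_y|G_B|$. Put
$$\varepsilon=z^{-1/4800}>1/N,\qquad\eta=\varepsilon^{1/72}.$$

Call a set *splittable* if, for some $\ell\in\mathcal L$ and some class $a+\ell^j\mathbb Z$, it has at least $\varepsilon N$ elements inside the class and at least $\varepsilon N$ outside it. Split $B$ repeatedly in this way until no piece is splittable. There are then at most $1/\varepsilon$ pieces. Any two pieces were separated at some step by a residue class, so Lemma 6(a) applies to every pair.

*Small pieces.* Let $B_1,B_2,\dots$ be the pieces with $\mu(B_i)\le\eta$. For nonnegative numbers $u_i$,
$$\sum_iu_i\le\max_iu_i+\sum_{i\ne i'}\min(u_i,u_{i'}).$$
Apply this to $u_i=|G_{B_i}(x,y)|$. Lemma 5 and Lemma 6(a) give
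$$\Theta\Big(\bigcup_iB_i\Big)\ll\eta^{1/4}+z^{-1/400}+\varepsilon^{-2}z^{-1/1200}\ll\varepsilon^{1/288}.\tag{13}$$

*Large pieces.* Let $C$ be a piece with $\mu(C)>\eta$, and put $F_\ell(x,y)=|G_C(\ell x,\ell y)|$. Fix $\ell\in\mathcal L$. Since $\mu(C)>\varepsilon$ and $\varepsilon N>1$, there is a largest $j\ge0$ for which some class modulo $\ell^j$ contains at least $\varepsilon N$ elements of $C$. Let $C'$ be the part of $C$ in that class.

Since $C$ is not splittable, $\mu(C\setminus C')<\varepsilon$. By the maximality of $j$, Lemma 6(b) applies to $C'$. By (11), replacing $C'$ with $C$ changes the integral in that lemma by at most $2\varepsilon^{1/2}$. Hence
$$\int\sup_y\min(F_\ell,F_{\ell'})\,dx\ll\varepsilon^{1/12}\qquad(\ell'\in\mathcal L,\ \ell'\ne\ell).$$
For $\ell'=\ell$ this integral is at most $1$.

For any $\tau>0$ we have $F_\ell\le\min(F_\ell,\tau)+F_\ell^2/\tau$, and
$$\Big(\frac1L\sum_\ell\min(F_\ell,\tau)\Big)^2\le\frac\tau{L^2}\sum_{\ell,\ell'}\min(F_\ell,F_{\ell'}).$$
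Take suprema in $y$, integrate, and use (11) and Cauchy–Schwarz. This gives
$$\Theta(C)\ll\tau^{-1}+\big(\tau(\varepsilon^{1/12}+L^{-1})\big)^{1/2}.$$
With $\tau=\varepsilon^{-1/36}$ we get $\Theta(C)\ll\varepsilon^{1/36}$.

There are at most $1/\eta$ large pieces, so together they contribute $O(\varepsilon^{1/72})$. With (13), this gives $\Theta(B)\ll\varepsilon^{1/288}\le z^{-2\gamma}$. $\square$

## 4. The upper bounds

### Proof of Theorem 2

We may assume that $N$ is large in terms of $K$. Let $z$ be the least power of two exceeding $(\log N)^{4(K+4)/\gamma}$. Put $A_\nu=\{n_1,\dots,n_\nu\}$.

**Step 1: smoothing.** Fix $x$ and $\nu\le N$. Let $F(y)=\sum_{k\le\nu}\varphi(n_kx+y)$ and $\sigma=\sup|F|$. The function $F$ has mean zero, and
$$1_{[a,b)}(\{u\})-(b-a)=\varphi(u-b)-\varphi(u-a).$$
Hence
$$|F(0)|\le\Delta_\nu(x)\le2\sigma.\tag{14}$$

We have $F(y+u)\le F(y)+Nu$ for $u\ge0$. So one of $F$ and $-F$ is at least $\sigma-5$ throughout some interval of length $4/N$. The Fejér kernel $\mathcal K_N$ satisfies $\mathcal K_N(u)\le1/(4Nu^2)$ for $|u|\le1/2$, so it has mass at least $3/4$ on $[-2/N,2/N]$. Therefore $\|F*\mathcal K_N\|_\infty\ge\sigma/2-5$.

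The function $F*\mathcal K_N$ is an average of partial Fourier sums of $F$, and $\hat\varphi(h)=-1/(2\pi ih)$ for $h\ne0$. It follows that
$$\Delta_\nu(x)\ll1+\sqrt N\sup_{H\le N,\ y}\Big|\sum_{1\le h\le H}\frac{e(hy)}h\,g_{A_\nu}(hx)\Big|.$$

Factor $h=sr$, where $r$ is rough and all prime factors of $s$ are at most $z$. Define
$$R_B(x)=\sup_{H\le N,\ y}\Big|\sum_{\substack{1<r\le H\\r\text{ rough}}}\frac{e(ry)}r\,g_B(rx)\Big|,\qquad R^*=\max_{\nu\le N}R_{A_\nu},\qquad g^*=\max_{\nu\le N}|g_{A_\nu}|.$$
Then
$$\Delta_N^*(x)\ll1+\sqrt N\sum_s\frac{g^*(sx)+R^*(sx)}s,\qquad\sum_s\frac1s\ll\log z\ll_K\log\log N.\tag{15}$$
The Carleson–Hunt inequality gives $\int_Eg^*(sx)\,dx\ll|E|^{1/2}$. We shall prove that, for every measurable $E$,
$$\int_ER^*\ll|E|^{3/4}\log\log N+z^{-\gamma/4}(\log N)^3.\tag{16}$$
The supremum of the integral of a function over sets of a given measure depends only on its distribution. So (16) also holds for $R^*(sx)$. Thus (15) and (16) imply (2).

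**Step 2: extracting the bilinear part.** Let $P^-(m)$ be the least prime factor of $m$, and let $\omega_L(m)$ count the distinct prime factors of $m$ in $(L,2L]$. Let $(L,M)$ range over pairs of powers of two with $L\ge z$ and $2Lz^2\le M\le N$. With $\ell$ denoting a prime, define
$$c_r=\sum_{(L,M)}\ \sum_{\substack{\ell m=r,\ \ L<\ell\le2L\\M<m\le2M,\ \ P^-(m)>L}}\frac1{1+\omega_L(m)}.$$
These coefficients are supported on finitely many rough integers $r>1$. For a given $r$, only the $L$ with $P^-(r)\in(L,2L]$ can contribute. Since $1+\omega_L(r/\ell)\ge\omega_L(r)$, we have $0\le c_r\le1$. Moreover, $c_r=1$ if $r\le N$ is rough and squarefree and $r>4L^2z^2$.

Let $\mathcal E$ be the set of rough $r\in(1,N]$ with $c_r\ne1$. Each such $r$ is either divisible by $p^2$ for some prime $p>z$, or satisfies $r\le4p^4$ with $p=P^-(r)$. By Mertens' estimates,
$$\sum_{r\in\mathcal E}\frac1r\ll\frac{\log N}z+\sum_{p\le N}\frac1p\prod_{p\le p'\le4p^3}\Big(1-\frac1{p'}\Big)^{-1}\ll\log\log N.\tag{17}$$

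For each of the $O((\log N)^2)$ pairs $(L,M)$, apply Proposition 7 with
$$\beta_m=\frac Mm\cdot\frac{1_{P^-(m)>L}}{1+\omega_L(m)}\qquad(M<m\le2M).$$
For every $B\subset A_N$, this gives
$$\int\sup_y\Big|\sum_r\frac{c_r}r\,e(ry)g_B(rx)\Big|\,dx\ll z^{-2\gamma}(\log N)^2.$$
Truncating to $r\le H\le N$ amounts to convolving in $y$ with a Dirichlet kernel of $L^1$ norm $O(\log N)$. Consequently
$$R_B(x)\le\sum_{r\in\mathcal E}\frac{|g_B(rx)|}r+R_B'(x),\qquad\text{where }\ R_B'\ge0,\quad\int R_B'\ll z^{-2\gamma}(\log N)^3.\tag{18}$$

**Step 3: the maximum over $\nu$.** Let $2^{n-1}<N\le2^n$. For $0\le j\le n$, split $A_N$ into consecutive blocks of $2^{n-j}$ elements, the last possibly shorter. Call this family $\mathcal B_j$. It has at most $2^j$ blocks, each with $\mu(B)\le2^{1-j}$. Each $A_\nu$ is a disjoint union of at most one block from each family, so
$$R^*\le\sum_{j=0}^n\max_{B\in\mathcal B_j}R_B.$$

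If $2^j\le z^\gamma$, use (18), apply Lemma 5 to each dyadic part of $\mathcal E$, and sum using (17). This gives
$$\int_E\max_{B\in\mathcal B_j}R_B\ll2^{-j/4}|E|^{3/4}\log\log N+z^{-1/400}\log N+2^jz^{-2\gamma}(\log N)^3.$$
If $2^j>z^\gamma$, apply the triangle inequality and Lemma 5 to all rough $r\in(1,N]$. This gives
$$\int\max_{B\in\mathcal B_j}R_B\ll z^{-\gamma/4}\log N.$$
Summing over $j$ proves (16), and hence (2).

Finally, let $E$ be the set in (3). By (2),
$$t|E|\ll_K|E|^{1/2}+|E|^{3/4}\log\log N+(\log N)^{-K}.$$
Hence
$$|E|\ll_Kt^{-2}+t^{-4}(\log\log N)^4+t^{-1}(\log N)^{-K},$$
which is $O_K(t^{-2})$ in the stated range. $\square$

### Proof of Theorem 1(a)

Put $a_j=\psi(2^j)/\log j$ for $j\ge2$. By monotonicity of $\psi$, the series (1) converges if and only if $\sum a_j^{-2}<\infty$. Convergence and monotonicity also imply $\psi(2^j)\gg_\psi\sqrt j$.

Fix $\delta>0$. For large $j$ we may apply (3) with $K=2$, $N=2^{j+1}$ and $t=\min(\delta a_j,j)$. The resulting measures are summable in $j$. By the Borel–Cantelli lemma, for almost every $x$ and all large $j$,
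$$\Delta^*_{2^{j+1}}(x)\ll\delta\,2^{j/2}\psi(2^j).$$
Thus $\limsup\Delta_N(x)/(\sqrt N\psi(N))\ll\delta$ almost everywhere. Now let $\delta\to0$ along a sequence. $\square$

## 5. The lower bounds

**Proposition 8.** *There is an absolute constant $c>0$ such that, for all large $N$ and all $1\le t\le N^{1/4}$, some set $B$ of at most $N$ positive integers satisfies*
$$\Big|\Big\{x\in\mathbb T:\Big|\sum_{n\in B}\varphi(nx)\Big|>c\,t\sqrt N\log\log N\Big\}\Big|\ge c\,t^{-2}.$$

*Proof.* Let $y=\lfloor\sqrt{\log N}\rfloor$ and $P=\prod_{p\le y}p$. Let $\mathcal D$ be the set of divisors of $P^y$, and let $\mathcal D'$ consist of those divisible by $P$. Then
$$D:=\#\mathcal D=(y+1)^{\pi(y)}=N^{o(1)},\qquad\#\mathcal D'=y^{\pi(y)}\ge D/3.$$
Put $F(\theta)=\sum_{d\in\mathcal D}\varphi(d\theta)$. For $n\in\mathcal D'$,
$$|\hat F(n)|=\frac1{2\pi}\sum_{h\mid n}\frac1h\ge\frac1{2\pi}\prod_{p\le y}\Big(1+\frac1p\Big)\gg\log\log N.\tag{19}$$

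Set $Q=\lceil(t^2D)^{1/3}\rceil$ and $I=\lfloor N/(DQ^3)\rfloor$. For large $N$ we have $I\ge D^2$ and $IDQ^3\asymp N$. For $u\in\mathbb T^3$, define
$$F_u(\theta)=\sum_{k\in\{1,\dots,Q\}^3}F(\theta+k\cdot u),\qquad\sigma(u)=\|F_u\|_2.$$

*The variance is large on a set of measure $\gg t^{-2}$.* Let $\delta=1/(20Q)$, and write $\|\cdot\|$ for the distance to the nearest integer. Put
$$\Omega_n=\{u\in\mathbb T^3:\|nu_i\|\le\delta\text{ for }i=1,2,3\},\qquad\Omega=\bigcup_{n\in\mathcal D'}\Omega_n.$$
If $u\in\Omega_n$, then $\operatorname{Re}e(nk\cdot u)\ge1/2$ for every $k$ in the sum defining $F_u$. So $|\hat F_u(n)|\ge\frac12Q^3|\hat F(n)|$. By (19),
$$\sigma(u)\gg Q^3\log\log N\qquad(u\in\Omega).\tag{20}$$

Suppose that $n/n'=a/b$ in lowest terms, with $a\ge b$. For uniform $v\in\mathbb T$, the pair $(nv,n'v)$ has the same law as $(av,bv)$. Given $av$, the point $bv$ is uniform on a coset of $\frac1a\mathbb Z/\mathbb Z$. Therefore
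$$|\Omega_n\cap\Omega_{n'}|\le\big(2\delta(2\delta+1/a)\big)^3\ll\delta^6+\delta^3a^{-3}.$$
Since $\sum_{a\ge b\ge1}a^{-3}<\infty$ and $D\delta^3\asymp t^{-2}$, we obtain
$$\sum_{n,n'\in\mathcal D'}|\Omega_n\cap\Omega_{n'}|\ll t^{-2},\qquad\sum_{n\in\mathcal D'}|\Omega_n|\gg t^{-2}.$$
By Cauchy–Schwarz, $|\Omega|\gg t^{-2}$.

*Independent copies.* Let $\theta_1,\dots,\theta_I$ be independent and uniform on $\mathbb T$, and put $Y=\sum_{i\le I}F_u(\theta_i)$. For fixed $u\in\Omega$, the summands are independent, have mean zero, and are bounded by $DQ^3$. By (20) and $I\ge D^2$,
$$\mathbb EY^2=I\sigma^2,\qquad\mathbb EY^4\le3I^2\sigma^4+I\sigma^2D^2Q^6\ll I^2\sigma^4.$$
The Paley–Zygmund inequality gives $|Y|\ge\frac12\sqrt I\sigma$ with probability $\gg1$. Also
$$\sqrt I\,Q^3=\sqrt{IDQ^3}\,\sqrt{Q^3/D}\gg t\sqrt N.$$
Hence $|Y|\gg t\sqrt N\log\log N$ on a set of $(u,\theta)\in\mathbb T^{I+3}$ of measure $\gg t^{-2}$.

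*Passing to integers.* Substitute $(u,\theta)=(x,Rx,R^2x,\dots,R^{I+2}x)$, with $x$ uniform on $\mathbb T$. As the integer $R$ tends to infinity, the law of this vector converges weakly to Haar measure, because each nontrivial character eventually has integral zero. The function $Y$ is continuous almost everywhere. So the preceding lower bound persists, with smaller constants, for large $R$.

After the substitution, $Y=\sum_{n\in B}\varphi(nx)$, where
$$B=\big\{d\,(R^{i+2}+k_1+k_2R+k_3R^2):\ d\in\mathcal D,\ 1\le i\le I,\ k\in\{1,\dots,Q\}^3\big\}.$$
For large $R$, these $IDQ^3\le N$ integers are distinct. $\square$

### Proof of Theorem 1(b)

With $a_j=\psi(2^j)/\log j$, we now have $\sum\max(a_j,1)^{-2}=\infty$. Choose $w_j\ge1$ tending to infinity so slowly that $t_j=w_j\max(a_j,1)$ still satisfies $\sum t_j^{-2}=\infty$. Let $\mathcal J$ be the set of sufficiently large $j$ with $t_j\le j$. The other indices contribute a finite amount, so $\sum_{j\in\mathcal J}t_j^{-2}=\infty$.

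For $j\in\mathcal J$, apply Proposition 8 with $N=2^{j-1}$ and $t=t_j$. This gives a set of integers $B_j$ and a set $E_j\subset\mathbb T$, with $|E_j|\ge ct_j^{-2}$, on which the sum over $B_j$ is large.

We choose positive integers $q_j$ inductively, and put $E_j'=\{x:q_jx\in E_j\}$. For fixed measurable $E,E'\subset\mathbb T$, we have
$$|\{x\in E':qx\in E\}|\to|E|\,|E'|\qquad(q\to\infty).$$
We can therefore take $q_j$ so large that $q_jB_j$ lies beyond all earlier blocks, and
$$\Big|\bigcap_{l\in\mathcal J,\ i\le l\le j}(E_l')^c\Big|\le\Big(1-\tfrac12|E_j|\Big)\Big|\bigcap_{l\in\mathcal J,\ i\le l<j}(E_l')^c\Big|\qquad\text{for all }i\le j.$$
Since $\sum|E_j|=\infty$, almost every $x$ lies in infinitely many $E_j'$.

Let $(n_k)$ enumerate $\bigcup_{j\in\mathcal J}q_jB_j$ in increasing order. Fewer than $2^j$ terms occur up to the end of block $j$. The sum over this block is the difference of two initial sums. So for $x\in E_j'$, one of these two sums, of some length $N<2^j$, satisfies
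$$\Big|\sum_{k\le N}\varphi(n_kx)\Big|\gg t_j\,2^{j/2}\log j\ge w_j\,2^{j/2}\psi(2^j)\ge w_j\sqrt N\,\psi(N).$$
As $w_j\to\infty$, the second limit superior in Theorem 1(b) is infinite almost everywhere. By (14), so is the first. $\square$
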